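\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Height gap and Cheeger constant in large dimension]{Height gap and Cheeger constant of linear groups in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 20F69; Secondary 11G50, 20G30}
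\keywords{Linear groups, heights, growth, amenability.}

\begin{abstract}
We show that a finite symmetric subset of $GL_d(\overline{\mathbb Q})$ generating a non virtually solvable group has normalized height at least $\exp(-d^{o(1)})$. Over $\mathbb Q$, and over all number fields without a large abelian subfield, we obtain the quasi-polynomial bound $\exp(-C\log^4 d)$. We deduce bounds of the same shape for the Cheeger constant and the algebraic entropy of non-amenable linear groups in characteristic zero.
\end{abstract}

\maketitle

This note studies how the invariants considered in \cite{BG1} can degenerate when the dimension grows. The letter $C$ stands for an absolute constant, which may change from line to line.

\section{Heights in linear groups}

Throughout, $d\geq 3$, $\Sigma$ is a finite symmetric set of invertible $d\times d$ matrices containing the identity, and $\Gamma=\langle\Sigma\rangle$. In this section the entries lie in a number field $K$.

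A \textit{place} is an embedding $v$ of $\Qb$ in $\mathbb C$ (Archimedean) or in some $\Qb_p$ (finite), these fields carrying their usual absolute values. If $F(v)$ depends only on the restriction of $v$ to a number field $K'$, we put
\[
\int F=\frac{1}{[K':\Q]}\sum_{v}F(v)=\int_\infty F+\int_f F ,
\]
where the sum runs over all embeddings of $K'$ and is split into its Archimedean and finite parts. Thus $\int_\infty$ is an average, and the product formula reads $\int\log|x|_v=0$ for $x\in\Qb^\times$.

\begin{definition}
Let $R_v(\Sigma)=\lim_j\max_{\gamma\in\Sigma^j}\|\gamma\|_v^{1/j}$ be the joint spectral radius at $v$. The \textbf{normalized height} of $\Sigma$ is $\hh(\Sigma)=\int\log R_v(\Sigma)$.
\end{definition}

Breuillard's height gap theorem \cite{Br1} says that $\hh(\Sigma)\geq\varepsilon(d)>0$ unless $\Gamma$ is virtually solvable. It is the arithmetic input which allowed him, in \cite{Br2}, to make the uniform Tits alternative of Breuillard and Gelander \cite{BG1,BG2} depend on the dimension alone. We prove:

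\begin{theorem}\label{main}(Height gap in large dimension)
If $\Sigma\subset GL_d(\Qb)$ and $\Gamma$ is not virtually solvable, then
\[
\hh(\Sigma)\geq\exp\big(-d^{\,C/\log\log d}\big).
\]
\end{theorem}

Let $D_K$ be the degree of the largest subfield of $K$ which is abelian over $\Q$. When $D_K$ is moderate there is a much better bound, whatever the degree of $K$:

\begin{theorem}\label{quasi}(Quasi-polynomial height gap)
If $\Sigma\subset GL_d(K)$ and $\Gamma$ is not virtually solvable, then
\[
\hh(\Sigma)\geq\exp\big(-C\log^4(dD_K)\big).
\]
\end{theorem}

No value of $\varepsilon(d)$ is given in \cite{Br1}. Chen, Hurtado and Lee \cite{CHL} found a second proof for symmetric sets. Their bound involves the length of an almost law for $U(d)$, which they estimate by $10^{10^d}$, and a constant coming from the escape lemma of Eskin, Mozes and Oh \cite{EMO}. They note that $\varepsilon(d)\leq C/d$, and they record Breuillard's question whether $\varepsilon(d)$ is at least a negative power of $d$. We do not settle that question. Theorem \ref{quasi} comes within a power of the logarithm in the exponent, in particular for subgroups of $GL_d(\Q)$.

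Both theorems reduce to the case of a simple group:

\begin{lemma}\label{reduction}
If $\Sigma\subset GL_d(K)$ and $\Gamma$ is not virtually solvable, there are a simple Lie algebra $V$ of dimension at most $d^2$ and a finite index subgroup $\Gamma_1$ of $\Gamma$, generated by $\Sigma_1=\Gamma_1\cap\Sigma^{12d}$, which acts on $V$ as a Zariski dense subgroup of $G=\mathrm{Aut}(V)^\circ$. The action is defined over a number field $K_1$ with $D_{K_1}\leq dD_K$, and $\hh(\Sigma_1|V)\leq 24d\,\hh(\Sigma)$.
\end{lemma}

The main new ingredient is a statement about a single matrix.

\begin{definition}
An \textbf{adelic norm} on a finite dimensional $K$-vector space $V$ assigns to each embedding $v$ of $K$ a norm $\|\cdot\|_v$ on $V\otimes_v\mathbb C$ or $V\otimes_v\Qb_p$, Hermitian or ultrametric respectively. These are required to be equivalent to the supremum norm in a fixed basis, and almost all equal to it. For $0\neq y\in V\otimes\Qb$ and $g\in GL(V)$ put
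\[
\hgt(y)=\int\log\|y\|_v,\qquad \delta_v(g)=\log\max(\|g\|_v,\|g^{-1}\|_v),\qquad \delta(g)=\int\delta_v(g).
\]
The function $\hgt$ is bounded below by the product formula. We call $y$ a \textbf{shortest vector} if $\hgt(y)\leq\inf\hgt+\frac1{10}$.
\end{definition}

\begin{theorem}\label{short}(Spectrum of a shortest vector)
Let $n\geq C$, and let $V$ be a $K$-vector space of dimension at most $n$ with an adelic norm. Let either
\[
\text{\rm(I)}\quad \Lambda=N=n^{C/\log\log n},\qquad\text{or}\qquad
\text{\rm(II)}\quad \Lambda=C\log^4(nD_K),\quad N=C\log(nD_K).
\]
Let $y$ be a shortest vector and let $g\in GL(V)$ satisfy $\delta(g)\leq e^{-4\Lambda}$. Then $g$ is diagonalizable on $\Qb[g]y$, the ratios of its eigenvalues on this space are roots of unity, and at most $N$ primes in all divide their orders.
\end{theorem}

Zariski density supplies a short word contradicting the last assertion, and the height gap follows. This scheme is borrowed from permutation groups, where Babai and Seress \cite{BS} used the fact that a permutation of very large order has a non-trivial power of small support. The role of eigenvalues differing by roots of unity of prime power order goes back to Blichfeldt \cite{Bl}. The difficulty here lies in the Jordan blocks. A quasi-unipotent element of $GL_n(\Z)$ may become unipotent only at a power of size $e^{\sqrt{n\log n}}$, so we cannot take the powers which that scheme calls for. Most of the work goes into excluding such blocks.

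\section{Cheeger constant and algebraic entropy}

We use the following invariants from \cite{BG1}.

\begin{definition}
The \textbf{$\ell^2$-Kazhdan constant}, the \textbf{Cheeger constant} and the \textbf{algebraic entropy} of $(\Gamma,\Sigma)$ are
\[
\kappa_\Gamma(\Sigma)=\inf_{\|f\|_2=1}\max_{s\in\Sigma}\|sf-f\|_2,\qquad
h_\Gamma(\Sigma)=\inf_A\frac{\#\partial A}{\#A},\qquad
S_\Gamma(\Sigma)=\lim_j\frac{\log\#\Sigma^j}{j}.
\]
Here $f\in\ell^2(\Gamma)$, $A\subset\Gamma$ is finite and non-empty, and $\partial A=A\setminus\bigcap_{s\in\Sigma}sA$.
\end{definition}

For a fixed non virtually solvable linear group, lower bounds uniform in $\Sigma$ were proved in \cite{EMO} for the entropy (in characteristic zero) and in \cite{BG1,BG2} for the other two invariants. By \cite{Br2} there are unspecified bounds depending only on $d$. Examples of Grigorchuk and de la Harpe \cite{GH} show that these must tend to $0$ as $d\to\infty$. We obtain:

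\begin{theorem}\label{measure}
Let $F$ be a field of characteristic zero and let $\Sigma\subset GL_d(F)$ generate a non virtually solvable group $\Gamma$. Put $\eta=\exp(-d^{\,C/\log\log d})$. Then every probability measure $\nu$ on $\Gamma$ satisfies
\[
\max_{s\in\Sigma}\|s\nu-\nu\|_1\geq 2\eta .
\]
If $F$ is a number field, one can also take $\eta=\exp(-C\log^4(dD_F))$.
\end{theorem}

Take for $\nu$ the measure $|f|^2$, the uniform measure on $A$, and the uniform measure on $\Sigma^j$. This gives:

\begin{corollary}
With the same notation, $\kappa_\Gamma(\Sigma)\geq\eta$, $h_\Gamma(\Sigma)\geq\eta$ and $\#\Sigma^{j+1}\geq(1+\eta)\#\Sigma^j$ for all $j$. In particular, for a non-amenable subgroup of $GL_d(\Q)$, all three invariants are at least $\exp(-C\log^4d)$ for every $\Sigma$.
\end{corollary}

\section{Proofs}

From now on the integer $n$ is larger than a suitable absolute constant.

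\subsection{Simple groups and almost invariant norms}

\begin{proof}[Proof of Lemma \ref{reduction}]
The Lie algebra of the Zariski closure of $\Gamma$, modulo its radical, is non-zero and defined over $K$. Over $\Qb$ it has at most $d$ simple ideals. Let $V$ be one of them, and let $\Gamma_1$ consist of the elements which preserve $V$ and induce on it an element of $G$. Then $\Gamma_1$ has Zariski dense image in $G$ and index $i\leq 6d$, so it is generated by its elements of length at most $2i-1$. As $V$ is a subquotient of the conjugation action on $d\times d$ matrices, $R_v(\Sigma_1|V)\leq R_v(\Sigma)^{24d}$. The Galois group of $K$ permutes the simple ideals, so $V$ is defined over an extension $K_1/K$ of degree at most $d$. If $A\subset K_1$ is abelian over $\Q$, then $[A:A\cap K]=[AK:K]\leq d$. Hence $D_{K_1}\leq dD_K$.
\end{proof}

The next lemma plays the part of the comparison between height and displacement in \cite{Br1}. Write $\delta_v(\Sigma)=\max_{s\in\Sigma}\delta_v(s)$.

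\begin{lemma}\label{norms}
Let $\Sigma\subset SL(V)$ with $\dim V\leq n$, and let $\hh=\hh(\Sigma)$. For every $\varepsilon>(n+1)\hh+2(n\hh)^{1/2}$ there is an adelic norm with $\int\delta_v(\Sigma)\leq\varepsilon$.
\end{lemma}

\begin{proof}
Keep the supremum norm at the finite places where $\Sigma$ preserves it. At each of the finitely many other embeddings of $K$, take $t$ slightly larger than $\log R_v(\Sigma)$. For the Rota--Strang norm $\sup_{j\geq0}e^{-jt}\max_{\gamma\in\Sigma^j}\|\gamma x\|$, every $s\in\Sigma$ has norm at most $e^t$. This settles the finite places.

At an Archimedean place let $\mathcal B$ be the ellipsoid of largest volume in the unit ball of that norm. Being unique, it is the unit ball of a Hermitian norm, which we choose. Write $s=Pu$ with $u$ unitary and $P$ positive, with eigenvalues $e^{x_i}$, so that $\sum x_i=0$. The old unit ball contains $\mathcal B$ and $e^{-t}P\mathcal B$, hence also $\frac12(1+e^{-t}P)\mathcal B$. Comparing volumes gives $\prod_i\cosh\frac{x_i-t}2\leq e^{nt/2}$. As $\operatorname{arccosh}e^z\leq z+\sqrt{2z}$, we get $x_i\leq(n+1)t+2\sqrt{nt}$. Integrate, using concavity of the square root.
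\end{proof}

\subsection{The spectrum of a shortest vector}

The proof of Theorem \ref{short} occupies this subsection and the next two. Put $Q=n^{10}$ and $L=\log Q$. According to the case, set
\begin{align*}
\text{(I)}\quad&\rho=\lceil n^{40/\log\log n}\rceil,&&k=\lfloor(\log n)^{3/4}\rfloor,&&\omega=(\rho+2)\log_2n,\\
\text{(II)}\quad&\rho=\lceil 1+\log_2(n^2D_K)\rceil,&&k=0,&&\omega=\rho.
\end{align*}
It is enough to prove the theorem with the smaller values
\[
\Lambda=2400\cdot4^k(L\omega)^2,\qquad N=42\cdot 4^k\rho .
\]

Restrict $g$ and the norms to $U=\Qb[g]y$. Let $\prod_{\lambda\in T}(x-\lambda)^{m(\lambda)}$ be the minimal polynomial of $g$ on $U$, so that $\sum m(\lambda)\leq n$. Divide $g$ by an eigenvalue at which $m$ is largest. Then $1\in T$, the function $m$ is largest at $1$, and $\varepsilon:=\delta(g)\leq2e^{-4\Lambda}\leq Q^{-10}$. Write $\delta_v=\delta_v(g)$. Let $e_\lambda$ be the projections onto the generalized eigenspaces. For $f:T\to\Qb$ put $f(g)=\sum f(\lambda)e_\lambda$. Note that $f(g)y\neq0$ if $f\neq0$.

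We need a standard quantitative form of the equidistribution of numbers of small height.

\begin{lemma}\label{vandermonde}
If a ratio $\alpha$ of two elements of $T$ is not a root of unity of order at most $Q$, then
\[
\int_\infty\log^+\frac1{Q|1-\alpha|_v}+\int_f\log^+\frac1{|1-\alpha|_v}\leq n^{-9}.
\]
\end{lemma}

\begin{proof}
The Vandermonde determinant $\Delta=\prod_{0\leq i<j<Q}(\alpha^j-\alpha^i)$ is non-zero. Let $\Delta_v=|\Delta|_v^{2/(Q(Q-1))}$ and recall that $|\alpha|_v\leq e^{2\delta_v}$. At a finite place, $\Delta_v\leq e^{2Q\delta_v}\min(1,|1-\alpha|_v)$. At an Archimedean place, Hadamard's inequality and the bound $|\alpha^j-\alpha^i|_v\leq Qe^{2Q\delta_v}|1-\alpha|_v$ give
\[
\Delta_v\leq Q^{1/(Q-1)}e^{2Q\delta_v}\min(1,Q|1-\alpha|_v).
\]
By the product formula, the quantity to be estimated is at most $L/(Q-1)+2Q\varepsilon$.
\end{proof}

For Archimedean $v$, let $\pi_v$ be the probability measure on $T$ with $\pi_v(\lambda)$ proportional to $\|e_\lambda y\|_v^2$. Call $f$ \textit{admissible} if $f\neq0$ and $\int_f\log\|f(g)\|_v\leq\frac1{10}$.

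\begin{lemma}\label{basic}
We have $\int_\infty\log\|(g-\lambda)e_\lambda\|_v\leq-\Lambda$ for all $\lambda\in T$, and every admissible $f$ satisfies
\begin{equation}\label{star}
\int_\infty\log\sum_{\lambda\in T}|f(\lambda)|_v^2\,\pi_v(\lambda)\geq-\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
Fix an Archimedean $v$. In a suitable orthonormal basis $g=g_0+g_1$, with $g_0$ diagonal and $g_1$ strictly upper triangular. Comparing Hilbert--Schmidt norms, we see that $b=\|g_1\|$ satisfies
\[
b^2\leq n(e^{2\delta_v}-e^{-2\delta_v})\leq4n\delta_ve^{2\delta_v}.
\]
Let $r$ be $\frac12e^{-\delta_v}$ times the least of $1$ and the numbers $|1-\lambda/\mu|_v$, $\lambda\neq\mu$. Distinct eigenvalues are at least $2r$ apart. Put $\theta=\sum_{j=1}^n(b/r)^j$. On the circle $|z-\lambda|=r$ the Neumann series, which is finite, gives $\|(z-g)^{-1}-(z-g_0)^{-1}\|\leq\theta/r$. By Cauchy's formula, $e_\lambda$ is within $\theta$ of the corresponding orthogonal spectral projection of $g_0$, and
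\[
\|(g-\lambda)e_\lambda\|\leq r\theta\leq b(1+b/r)^n .
\]
So for every $x$, the numbers $\|x\|$ and $(\sum\|e_\lambda x\|^2)^{1/2}$ agree up to a factor $1+\sqrt n\,\theta\leq(1+nb/r)^n$. Hence
\[
\|f(g)y\|\leq(1+nb/r)^{2n}\,\|y\|\,\Big(\sum|f(\lambda)|^2\pi_v(\lambda)\Big)^{1/2}.
\]
Moreover
\[
\log(1+nb/r)\leq2\delta_v+2nQ\sqrt{4n\delta_v}+\sum_{\lambda\neq\mu}\log^+\frac1{Q|1-\lambda/\mu|_v}.
\]
Roots of unity of order at most $Q$ contribute nothing to the last sum. By Lemma \ref{vandermonde} and concavity, $\int_\infty\log(1+nb/r)\leq n^{-6}$ and $\int_\infty\log b\leq\varepsilon+\frac12\log(4n\varepsilon)$. The first assertion follows. The second follows from $\hgt(f(g)y)\geq\hgt(y)-\frac1{10}$.
\end{proof}

Call two distinct elements of $T$ \textit{adjacent} if their ratio is a root of unity whose order is a prime power not exceeding $Q$. Recall that $1-\zeta$ has norm $p$ if $\zeta$ has order $p^a>1$, and is a unit if the order of $\zeta$ has two distinct prime factors.

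\begin{lemma}\label{connected}
The graph $T$ is connected.
\end{lemma}

\begin{proof}
Suppose $T=T_1\sqcup T_2$ is a non-trivial partition with no edge across it. Let $q_i=\prod_{\lambda\in T_i}(x-\lambda)^{m(\lambda)}$, and write their resultant as $R=A_1q_1+A_2q_2$, the coefficients of the $A_i$ being minors of the Sylvester matrix. Then $1_{T_1}(g)=(A_2q_2)(g)/R$, so $\|1_{T_1}(g)\|_v\leq e^{Cn^2\delta_v}/|R|_v$ at finite places. Now $R$ is a product of at most $n^2$ differences of non-adjacent eigenvalues. By Lemma \ref{vandermonde}, $\int_f\log|R|_v^{-1}\leq n^2\varepsilon+n^{-7}$. Thus $1_{T_1}$ is admissible, and so is $1_{T_2}$. Adding the two inequalities (\ref{star}) contradicts $\pi_v(T_1)\pi_v(T_2)\leq\frac14$.
\end{proof}

Let $q(p)$ be the largest power of the prime $p$ not exceeding $Q$. Since $1\in T$, Lemma \ref{connected} shows that $T$ lies in the group of roots of unity $\prod_p\mu_{q(p)}$. We write $\lambda=(\lambda_p)_p$ and $\supp\lambda=\{p:\lambda_p\neq1\}$, and we use the Hamming distance on this product. Adjacent points are those at distance $1$. A \textit{$p$-line} is a maximal subset of $T$ on which all coordinates but the $p$-th are constant. A \textit{hyperplane} is a set of the form $\{\lambda:\lambda_p=\zeta\}$.

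\begin{lemma}\label{criterion}
Let $f\neq0$. Assume that for each prime $p$ and each $p$-line $\ell$ there is a polynomial with algebraic integer coefficients which is congruent to $f(\lambda)$ modulo $(x-\lambda)^{m(\lambda)}$ for every $\lambda\in\ell$. Then $f$ is admissible.
\end{lemma}

\begin{proof}
Let $v$ lie over $p$. Points on different $p$-lines differ by a $v$-adic unit. By the Chinese remainder theorem, $f(g)$ is a polynomial in $g$ of degree less than $n$ with $v$-integral coefficients. So $\|f(g)\|_v\leq e^{n\delta_v}$.
\end{proof}

An eigenvalue carrying a Jordan block must have many neighbours:

\begin{lemma}\label{jordan}
Put $w(\zeta)=(\log p)/\varphi(p^a)$ if $\zeta$ has order $p^a>1$. If $m(\lambda)\geq2$, then
\[
\Lambda\,m(\lambda)\leq3\sum_{\mu\text{ adjacent to }\lambda}m(\mu)\,w(\lambda/\mu).
\]
\end{lemma}

\begin{proof}
Let $c=\prod_{\mu\neq\lambda}(\lambda-\mu)^{m(\mu)}$, so that $\int_\infty\log|c|_v$ is the sum in the statement. The vector
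\[
y'=(g-\lambda)^{m(\lambda)-1}\prod_{\mu\neq\lambda}(g-\mu)^{m(\mu)}y=c\,\big((g-\lambda)e_\lambda\big)^{m(\lambda)-1}y
\]
is non-zero. Use the first expression at the finite places and the second, with Lemma \ref{basic}, at the Archimedean ones. This gives
\[
-\tfrac1{10}\leq\hgt(y')-\hgt(y)\leq n\varepsilon+\int_\infty\log|c|_v-(m(\lambda)-1)\Lambda ,
\]
and $m(\lambda)-1\geq m(\lambda)/2$.
\end{proof}

\subsection{Separation by hyperplanes}

We shall build admissible functions supported near a given point by making them vanish on a few hyperplanes. The proof below is in the spirit of the construction of $\varepsilon$-nets by random sampling.

\begin{proposition}\label{separate}
Let $\lambda\in T'\subset T$. There are at most $k$ hyperplanes such that the complement of their union in $T'$ has a connected component all of whose points are within distance $\rho$ of $\lambda$.
\end{proposition}

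\begin{proof}
In case (II), let $\alpha$ be a ratio of two elements of $T$, and let $j$ be its order. Then
\[
\varphi(j)=[K(\alpha):K]\,[\Q(\alpha)\cap K:\Q]\leq n^2D_K,
\]
so $j$ has at most $\rho$ prime factors. Hence $\diam T\leq\rho$ and no hyperplane is needed.

In case (I), let $\beta=2\log n/\log\rho\leq\frac1{20}\log\log n$. Denote by $B(x,R)$ the open ball in $T'$. Among the pairs $x\in T'$, $R>0$ with $\dist(x,\lambda)+R\leq\rho$, choose one minimizing $\#B(x,R)/R^\beta$. Comparison with $(\lambda,\rho)$ shows that $R\geq\sqrt\rho$. Let $W$ be the set of points of $T'$ at distance exactly $\lfloor R/2\rfloor$ from $x$. It suffices to cover $W$ by $k$ hyperplanes avoiding $x$, for then the component of $x$ lies in $B(x,R)$. For $w\in W$ and $0<\theta\leq\frac12$ we have $B(w,\theta R)\subset B(x,R)$, and by minimality
\begin{equation}\label{regular}
\#B(w,\theta R)\geq\theta^\beta\,\#B(x,R).
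\end{equation}

Define a random set $H$ as follows. Pick $z\in B(x,R)$ uniformly. If $\dist(z,x)<R/4$, let $H$ be empty. Otherwise pick uniformly a prime $p$ with $z_p\neq x_p$, and let $H=\{\mu:\mu_p=z_p\}$. Then $x\notin H$. If $w\in W$ and $\dist(z,w)<R/10$, then $\dist(z,x)\geq R/4$, and at least half of the choices of $p$ give $w\in H$. By (\ref{regular}),
\[
\mathbb P(w\in H)\geq a:=\tfrac12\,10^{-\beta}.
\]

Let $\theta=\exp(-\sqrt{\log n})$, and let $W_0\subset W$ be a maximal set with mutual distances at least $2\theta R$. By (\ref{regular}), $\#W_0\leq\theta^{-\beta}$. Assign to each $w\in W$ a point $w_0\in W_0$ with $\dist(w,w_0)<2\theta R$. Then $\mathbb P(w_0\in H,\ w\notin H)\leq8\theta$.

Take $k$ independent copies of $H$, and put $u=ak/2\geq(\log n)^{0.6}$. By Chernoff's bounds, the probability that some point of $W_0$ lies in fewer than $u$ copies is at most $\theta^{-\beta}e^{-u/4}$. The probability that, for some $w\in W$, at least $u$ copies contain $w_0$ but not $w$ is at most $n(16e\theta/a)^u$. Both are less than $\frac12$ for $n$ large. Outside these two events the copies cover $W$.
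\end{proof}

\subsection{Jordan blocks and the proof of Theorem \ref{short}}

To pass a Jordan block of size $j$, a function has to vanish to order $j$. It is essential that this costs a factor of about $j$ in mean square, rather than $4^j$. The argument is the pigeonhole construction of Bloch and P\'olya \cite{BP}.

\begin{lemma}\label{pigeon}
Let $j\geq1$ and $2jL<p\leq Q$, and write $q=q(p)$. There is $P\in\Z[t]$ divisible by $(t-1)^j$ such that, for every $\zeta\in\mu_q\setminus\{1\}$, we have $P(\zeta)\neq0$, and the mean of $|P(\zeta^c)|^2$ over $c\in(\Z/q)^\times$ is at most $4jL$.
\end{lemma}

\begin{proof}
Let $\Psi=(t^q-1)/(t-1)$. The ideal $(\Psi,(t-1)^j)$ has index $\Psi(1)^j=q^j$ in $\Z[t]$. Let $l=\lfloor j\log_2Q\rfloor+1\leq2jL$. As $2^l>q^j$, the ideal contains a non-zero polynomial $P_0$ of degree less than $l$ with coefficients in $\{0,\pm1\}$. Choose $P\equiv P_0$ modulo $\Psi$ divisible by $(t-1)^j$. Then $P(\zeta)=P_0(\zeta)$, which is non-zero because $\deg P_0<p-1$. By Parseval's identity the mean of $|P_0|^2$ on $\langle\zeta\rangle$ is at most $l$, and the generators form at least half of this group.
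\end{proof}

\begin{proposition}\label{semisimple}
We have $m(\lambda)=1$ for all $\lambda\in T$.
\end{proposition}

\begin{proof}
Suppose $m(1)\geq2$. We shall produce so many admissible functions with nearly disjoint supports that one of them violates (\ref{star}).

\smallskip
\textit{Step 1: choice of a scale.} For a set $S$ of primes not exceeding $Q$, let $T_S=\{\lambda\in T:S\subset\supp\lambda\}$. Put
\[
J_r(S)=\max\{m(\lambda):\lambda\in T_S,\ \#\supp\lambda\leq r\},\qquad A_t(r)=\sum_{\#S=t}J_r(S),
\]
where $\max\emptyset=0$. Let $B=32\cdot4^kL\omega$ and $\Phi(r)=\max_{t\geq0}A_t(r)/B^t$. In both cases (I) and (II), a point with $\#\supp\lambda\leq(\rho+2)\log_2n$ has $\#\supp\lambda\leq\omega$. So for $0\leq r\leq(\rho+2)\log_2n$ we have $A_t(r)\leq n\omega^t$ and $2\leq\Phi(r)\leq n$. Hence there is $r\geq 0$ with
\[
r+\rho+2\leq(\rho+2)\log_2n\qquad\text{and}\qquad\Phi(r+\rho+2)\leq2\Phi(r).
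\]
Let $s\leq\omega$ attain the maximum in $\Phi(r)$. Put $A=A_s(r)$, $J=J_{r+\rho+1}$ and $J'=J_{r+\rho+2}$. Then
\begin{equation}\label{levels}
\sum_{\#S=t}J'(S)\leq2B^{t-s}A\qquad\text{for all }t.
\end{equation}

\smallskip
\textit{Step 2: many sets without Jordan blocks.} Suppose $\#S=s$ and $J(S)\geq2$, the maximum being attained at $\lambda$. On the $p$-line through $\lambda$, the neighbours $\mu$ with $\mu_p\neq1$ have $m(\mu)\leq J'(S\cup\{p\})$, and their weights $w(\lambda/\mu)$ add up to at most $\log q(p)\leq L$. At most one neighbour has $\mu_p=1$. It has $m(\mu)\leq J'(S\setminus\{p\})$ and weight at most $\log p/(p-1)$. By Lemma \ref{jordan},
\[
\frac\Lambda3J(S)\leq L\sum_{p\leq Q}J'(S\cup\{p\})+\sum_{p\leq Q}\frac{\log p}{p-1}J'(S\setminus\{p\}).
\]
Sum over such $S$, separating $p\in S$ from $p\notin S$. Using (\ref{levels}) and Mertens' estimate $\sum_{p\leq Q}\log p/(p-1)\leq2L$, we get
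\[
\frac\Lambda3\sum_{\#S=s,\ J(S)\geq2}J(S)\leq2LA\Big((s+1)B+s+2+\frac2B\Big)\leq6L\omega BA .
\]
By the choice of $\Lambda$, the sum on the left is at most $A/4$. This rules out $s=0$, since then $J(\emptyset)\geq A\geq2$. It also shows that at least $3A/4$ sets of size $s$ satisfy $J_r(S)=J(S)=1$.

Discard those containing a prime $p\leq2L\,J(S\setminus\{p\})$. Their number is at most
\[
\sum_{\#F=s-1}2L\,J(F)\leq4LA/B\leq A/4.
\]
The remaining family $\mathcal F$ has at least $A/2$ members, so
\begin{equation}\label{shadow}
\sum_{\#F=s-1}J(F)\leq\frac4B\,\#\mathcal F .
\end{equation}

\smallskip
\textit{Step 3: an admissible function for each $S\in\mathcal F$.} Apply Proposition \ref{separate} to $T_S$ and to a point of $T_S$ with $\#\supp\leq r$. We get at most $k$ hyperplanes $\{\lambda_{p_i}=\zeta_i\}$ and a component $X_S$ of their complement in $T_S$, on which $\#\supp\leq r+\rho$. For $p\in S$ let $P_p$ be given by Lemma \ref{pigeon} with $j=J(S\setminus\{p\})$, and let $c_p$ be a positive integer prime to $p$. Put
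\begin{equation}\label{function}
f(\lambda)=1_{X_S}(\lambda)\prod_{p\in S}P_p(\lambda_p^{c_p})\prod_i(\lambda_{p_i}-\zeta_i).
\end{equation}
This function does not vanish on $X_S$. We check the condition of Lemma \ref{criterion} on a $p$-line $\ell$.

We may assume that $\ell$ meets $X_S$, so that $\#\supp\leq r+\rho+1$ on $\ell$. A point of $\ell\setminus X_S$ is adjacent to $X_S$. So either it lies on one of the hyperplanes with $p_i=p$, or it is outside $T_S$, in which case $p\in S$ and $\lambda_p=1$. In both cases another factor of (\ref{function}) vanishes there. Thus on $\ell$ the factor $1_{X_S}$ may be dropped. Since $\lambda/\lambda_p$ is a fixed root of unity on $\ell$, what remains is a polynomial in $\lambda$ with algebraic integer coefficients. At the points of $\ell\cap T_S$ we have $m=1$, because $J(S)=1$. At the possible remaining point the polynomial vanishes to order at least $J(S\setminus\{p\})$, which is at least the value of $m$ there. So $f$ is admissible.

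Apply (\ref{star}) and average over all choices of the $c_p$ modulo $q(p)$. By concavity of the logarithm,
\begin{equation}\label{cell}
-\frac12\leq\int_\infty\log\pi_v(X_S)+k\log4+\sum_{p\in S}\log\big(4L\,J(S\setminus\{p\})\big).
\end{equation}

\smallskip
\textit{Step 4: averaging over $\mathcal F$.} Let $\mathbb E$ be the average over $S\in\mathcal F$. A point of $T$ lies in at most $\omega^s$ of the sets $X_S$. Hence, for every Archimedean $v$,
\begin{equation}\label{mass}
\mathbb E\log\pi_v(X_S)\leq s\log\omega-\log\#\mathcal F .
\end{equation}
For $\#F=s-1$, let $\deg F$ be the number of members of $\mathcal F$ containing $F$. A random member of $\mathcal F$, listed in random order, has Shannon entropy $\log\#\mathcal F+\log s!$. By the chain rule, this is at least the sum of the entropies of the $s$ entries, each conditioned on all the others. That is,
\[
\mathbb E\sum_{p\in S}\log\deg(S\setminus\{p\})\leq\log\#\mathcal F+s\log s .
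\]
On the other hand, by Jensen's inequality and (\ref{shadow}),
\[
\mathbb E\sum_{p\in S}\log\frac{J(S\setminus\{p\})}{\deg(S\setminus\{p\})}
\leq s\log\Big(\frac1{s\,\#\mathcal F}\sum_{\#F=s-1}J(F)\Big)\leq s\log\frac4{sB}.
\]
Insert these two estimates and (\ref{mass}) in the average of (\ref{cell}). As $s\geq1$, we obtain
\[
-\frac12\leq k\log4+s\log\frac{16L\omega}B=k\log4-s\log(2\cdot4^k)\leq-\log2,
\]
which is absurd.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{short}]
It remains to count the primes. Since $T$ is connected, it contains $M>\diam T/(2\rho+1)$ points at mutual distances larger than $2\rho$. Proposition \ref{separate} gives a component near each of them, and these components are disjoint. The corresponding functions (\ref{function}), with $S=\emptyset$, are admissible as in Step 3, because now $m\equiv1$. Averaging (\ref{star}) over them yields $-\frac12\leq k\log4-\log M$. Therefore $\diam T\leq6\cdot4^k\rho$.

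Let $\mathcal P=\bigcup_{\lambda\in T}\supp\lambda$, and assume it is non-empty. For $p\in\mathcal P$ the function $\lambda_p-1$ is admissible. Also
\[
\sum_{p\in\mathcal P}|\lambda_p-1|_v^2\leq4\,\#\supp\lambda\leq4\diam T .
\]
Averaging (\ref{star}) over $\mathcal P$ gives $\#\mathcal P\leq4e^{1/2}\diam T\leq N$.
\end{proof}

\subsection{Words involving many primes and the proof of the height gap}

Let $V$, $G$, $\Sigma_1$, $K_1$ be as in Lemma \ref{reduction}, and let $n$ be the larger of $d^2$ and a large absolute constant. It suffices to bound $\hh(\Sigma_1|V)$ from below.

We use the linear form of escape from subvarieties: a non-zero matrix coefficient of a representation of $\Gamma_1$ of dimension at most $M$ does not vanish identically on $\Sigma_1^M$. Indeed, the spans of the sets $\Sigma_1^jx$ increase strictly until they become invariant.

\begin{lemma}\label{primes}
Let $\mathcal P$ be a finite non-empty set of primes, and let $M=\prod_{p\in\mathcal P}n^{3p}$. There is $g\in\Sigma_1^M$ which has, for each $p\in\mathcal P$, an eigenvalue $\lambda^{(p)}$ on $V$ that is not a root of unity of order prime to $p$.
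\end{lemma}

\begin{proof}
Choose an automorphism $\sigma_p$ of $\Qb$ raising every root of unity of order prime to $p$ to the $p$-th power. With traces taken on $V$, put
\[
f_p(\gamma)=\tr(\gamma^p)-\sigma_p(\tr\gamma).
\]
It suffices to find $g\in\Sigma_1^M$ with $\prod_pf_p(g)\neq0$. Applying $\sigma_p$ to matrix entries gives another representation $V^{\sigma_p}$ of $\Gamma_1$. So $f_p$ is a matrix coefficient of a representation of dimension at most $n^{2p}+n^2\leq n^{3p}$, and we need only show that $\prod f_p$ is not identically zero on $\Gamma_1$.

Let $H$ be the Zariski closure of $\Gamma_1$ in $G\times\prod_pGL(V^{\sigma_p})$. The $f_p$ extend to regular functions on $H$, and $H^\circ$ maps onto $G$. As $H^\circ$ is irreducible, it is enough to see that no $f_p$ vanishes on it. Let $\chi$ be the highest weight of $V$. The function $\tr(\gamma^p)$ on $G$ is an integer combination of irreducible characters, in which the character of highest weight $p\chi$ has coefficient $1$. If $f_p$ vanished on $H^\circ$, linear independence of characters would make this representation a composition factor of $V^{\sigma_p}$ under $H^\circ$. But by Weyl's formula its dimension exceeds $\dim V$.
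\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{quasi}]
Let $\Lambda$ and $N$ be as in Theorem \ref{short} for the field $K_1$, in either case. Apply Lemma \ref{primes} to the set $\mathcal P$ of the first $\lfloor N\rfloor+1$ primes, so that $\log M\leq CN^2\log N\log n$. Suppose some adelic norm on $V$ has $\int\delta_v(\Sigma_1)\leq e^{-4\Lambda}/M$. Then $\delta(g)\leq e^{-4\Lambda}$.

Choose $y_0$ with $\hgt(y_0)\leq\inf\hgt+\frac1{20}$. In the adjoint representation, $1$ is an eigenvalue of $g$. For each $\lambda$ among $1$ and the $\lambda^{(p)}$, take a non-zero linear form $\xi_\lambda$ vanishing on the other generalized eigenspaces of $g$. As $G$ is connected and irreducible on $V$, the function $u\mapsto\prod_\lambda\xi_\lambda(uy_0)$ is not identically zero on $\Gamma_1$. It is a matrix coefficient in dimension at most $n^{N+2}\leq M$, so it is non-zero at some $u\in\Sigma_1^M$.

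Now $y=uy_0$ is a shortest vector, and $1$ and all the $\lambda^{(p)}$ are eigenvalues of $g$ on $\Qb[g]y$. By Theorem \ref{short} each $\lambda^{(p)}$ is a root of unity, whose order must then be divisible by $p$. This exhibits more than $N$ primes, a contradiction.

By Lemma \ref{norms} it follows that $\hh(\Sigma_1|V)\geq e^{-8\Lambda}/(16nM^2)$. Case (I) gives Theorem \ref{main}, and case (II) gives Theorem \ref{quasi}.
\end{proof}

\subsection{Almost invariant measures}

We finally prove Theorem \ref{measure}, by a quantitative version of Furstenberg's argument against invariant measures on projective space.

We may assume that $F$ is a number field. Indeed, the virtually solvable subgroups of $GL_d(\mathbb C)$ have solvable subgroups of bounded index and derived length (see \cite{We}), so they satisfy a common law. By the Tits alternative \cite{Ti}, $\Gamma$ violates this law. Some homomorphism to $\Qb$ from the ring generated by the entries of $\Sigma$ preserves the violation, and we push $\nu$ forward to the image of $\Gamma$.

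Keep the notation of the previous subsection. Push $\nu$ forward once more, by a $\Gamma_1$-equivariant map $\Gamma\to\Gamma_1$. Since $\Sigma_1\subset\Sigma^{12d}$, the theorem follows from the lower bound just proved for $\hh=\hh(\Sigma_1|V)$ and the next statement.

\begin{proposition}
Let $\nu$ be a probability measure on $\Gamma_1$ with $\|s\nu-\nu\|_1\leq\theta$ for all $s\in\Sigma_1$. Then $\theta\geq n^{-C}\tau^2$, where $\tau=\min(1,\hh)$.
\end{proposition}

\begin{proof}
\textit{Choice of a place.} By Lemma \ref{norms}, fix an adelic norm with $\int\delta_v(\Sigma_1)\leq Cn(1+\hh)$. Let $x_0\in V\otimes\Qb$ be a highest weight vector, and let $V_2$ be the irreducible submodule of $V\otimes V$ generated by $x_0\otimes x_0$. Put $V_1=V$. By Burnside's theorem, $\Sigma_1^{n^4}$ contains a basis $I_i$ of $\mathrm{End}(V_i)$ for $i=1,2$. Let $\Delta_i=\det(\tr_{V_i}(uu'))_{u,u'\in I_i}\neq0$, and
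\[
E_v=\delta_v(\Sigma_1)+1_{\{v\text{ Archimedean}\}}+\log^+|\Delta_1|_v^{-1}+\log^+|\Delta_2|_v^{-1}.
\]
By the product formula, $\int E_v\leq n^C(1+\hh)$. So there is a place $v$ with $E:=E_v>0$ and $\log R_v(\Sigma_1|V)\geq n^{-C}\tau E$.

We work at this place, over a local field large enough to contain all the numbers involved. The norm then has an orthogonal basis, and we give $V\otimes V$ the tensor product norm. Numerical factors arise only if $v$ is Archimedean, and then $E\geq1$ absorbs them. By Cramer's rule, every $X\in\mathrm{End}(V_i)$ can be written
\begin{equation}\label{cramer}
X=\sum_{u\in I_i}c_uu,\qquad |c_u|\leq e^{n^CE}\|X\|.
\end{equation}

\textit{An element with a gap.} For every $m$ there is $\gamma\in\Sigma_1^m$ with $\|\gamma\|\geq R_v(\Sigma_1|V)^m$. Apply (\ref{cramer}) to a rank one operator $X$ with $\tr(\gamma X)=1$ and $\|X\|=\|\gamma\|^{-1}$. We find $u\in I_1$ with $|\tr(\gamma u)|\geq e^{-n^CE}\|\gamma\|$. Taking $m=\lceil n^C/\tau\rceil$, we obtain an element $a=\gamma u\in\Sigma_1^{2m}$ with an eigenvalue of modulus at least $e^{nE}$.

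As $\det a=1$, two consecutive moduli of eigenvalues $t_+>t_-$ satisfy $t_+/t_-\geq e^E$. Let $V=V^+\oplus V^-$ be the corresponding $a$-invariant splitting, with projections $P^\pm$. Eigenvalues on opposite sides of the gap are at least $e^{-3mE}$ apart. So the resultant formula used in Lemma \ref{connected} gives $\|P^\pm\|\leq e^{n^CmE}$.

For $z\notin V^+\cup V^-$ put $\phi(z)=\log(\|P^+z\|/\|P^-z\|)$. If an operator $b$ in dimension at most $n$ has spectral radius $t>0$, Newton interpolation of $x^j$ at its eigenvalues gives $\|b^j\|\leq t^j(1+2j\|b\|/t)^n$ in the Archimedean case, and $\|b^j\|\leq t^j(\|b\|/t)^n$ otherwise. Applied to $a$ on $V^-$ and to $a^{-1}$ on $V^+$, this gives
\begin{equation}\label{drift}
\phi(a^jz)\geq\phi(z)+jE-n^C(m+\log j)E\qquad(j\geq1).
\end{equation}

\textit{A wandering set.} Every sum of two weights of $V$ is a weight of $V_2$. Indeed, the weights of an irreducible module are exactly the integral weights all of whose Weyl conjugates lie below the highest weight in the root order \cite[21.3]{Hu}. So $a$ has an eigenvector $w\in V_2$ with eigenvalue of modulus $t_+t_-$. Since $t_-^2<t_+t_-<t_+^2$, this vector is fixed by $P^+\otimes P^-+P^-\otimes P^+$.

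Let $z\in\Gamma_1x_0$, so that $z\otimes z\in V_2$. Apply (\ref{cramer}) to an operator of norm $\|w\|/\|z\|^2$ sending $z\otimes z$ to $w$, and then apply the above projection. We find $u\in I_2$ with
\[
\|P^+uz\|\,\|P^-uz\|\geq e^{-n^CE}\|z\|^2 .
\]
Each factor on the left is at most $e^{n^CmE}\|z\|$. Hence, for a suitable absolute constant $C_0$, the set
\[
Y=\{z\in\Gamma_1x_0:\ z\notin V^+\cup V^-,\ |\phi(z)|\leq n^{C_0}mE\}
\]
satisfies $\bigcup_{u\in I_2}u^{-1}Y=\Gamma_1x_0$. By (\ref{drift}) there is $j_0\leq n^Cm$ such that the sets $a^{ij_0}Y$, $i\geq0$, are disjoint.

Push $\nu$ forward to the orbit $\Gamma_1x_0$, and recall that $\#I_2\leq n^4$. The covering gives $\nu(Y)\geq n^{-4}-n^4\theta$. The first $2n^4$ disjoint translates give $\nu(Y)\leq\frac12n^{-4}+4n^4j_0m\,\theta$. Therefore $\theta\geq n^{-C}m^{-2}$.
\end{proof}

\begin{remark}
The degree $D_K$ is used only to bound the diameter of $T$ in Proposition \ref{separate}. We do not know whether it can be removed from Theorem \ref{quasi}. The argument of this subsection produces no free subgroup, so it gives no bound on the independence diameter of \cite{BG1}.
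\end{remark}

\end{document}
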